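\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]

\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\K}{\mathcal{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\LE}{\mathrm{G}}
\newcommand{\lE}{\mathrm{g}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\Flt}{\mathrm{Flt}}

\numberwithin{equation}{section}

\begin{document}

\title[Lattice points and successive minima]{A sharp bound on the lattice points of\\ a convex body via its successive minima}
\author{Claude}
\date{Autonomous unpublished manuscript}

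\begin{abstract}
We prove that a convex body $K\subset\R^n$ contains at most
$\prod_{i=1}^n(1/\lambda_i+1)$ lattice points, where $\lambda_1,\dots,\lambda_n$
are the successive minima of $K-K$, and that only lattice boxes attain this
bound. This is the conjecture of Betke, Henk and Wills with the integer parts
omitted. With the integer parts, we obtain the conjecture for all sufficiently
large dilates of every convex body, and in general up to the factor $(4/3)^n$.
We also show that the inequalities for Ehrhart coefficients, which Bey, Henk,
Henze and Linke proved for parallelepipeds and $0$-symmetric lattice-face
polytopes, hold for all lattice zonotopes and all lattice-face polytopes.
\end{abstract}

\maketitle

\section{Introduction}

We write $\K^n$ for the family of compact convex subsets of $\R^n$ having
interior points, and $DK=K-K$ for the difference body of $K\in\K^n$. The
$k$-dimensional volume is $\vol_k$, where $\vol_0$ of a point is $1$, and
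$\vol=\vol_n$. Further, $[n]=\{1,\dots,n\}$, the orthogonal projection of a set
$X$ onto a subspace $E$ is $X|E$, and $\LE(K)=\#(K\cap\Z^n)$ is the lattice
point enumerator. The {\em successive minima} of a $0$-symmetric $C\in\K^n$ in
an $n$-dimensional lattice $\Lambda$ are the numbers
\[
\lambda_i(C,\Lambda)=\min\{\lambda>0:\dim\lin(\lambda C\cap\Lambda)\geq i\},
\quad i\in[n].
\]
A linear map reduces all our questions to $\Lambda=\Z^n$, and in this case the
lattice is dropped from the notation. For bodies that need not be symmetric,
Minkowski's second theorem takes the following form (cf.~\cite{Gruber2007,Tointon}).

\begin{theorem}[Minkowski]\label{thm_mink}
For $K\in\K^n$ and every $n$-dimensional lattice $\Lambda$,
\[
\frac{\vol(K)}{\det\Lambda}\leq\prod_{i=1}^n\frac1{\lambda_i(DK,\Lambda)}.
\]
\end{theorem}

Betke, Henk and Wills \cite{BHW} proposed a discrete strengthening. They stated
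it for $0$-symmetric bodies, and the general form appears in \cite{BHHL,Mal}.

\begin{conjecture}[Betke, Henk, Wills, 1993]\label{conj_main}
For $K\in\K^n$,
\begin{equation}\label{eq:floor}
\LE(K)\leq\prod_{i=1}^n\left\lfloor\frac1{\lambda_i(DK)}+1\right\rfloor.
\end{equation}
\end{conjecture}

The symmetric planar case is in \cite{BHW}, and Malikiosis proved
\eqref{eq:floor} for $n\leq3$ \cite{Mal} and for ellipsoids \cite{MalEll}. In
general it was shown to hold up to the factor $2^{n-1}$ by Henk \cite{Henk}, and
up to $\frac4e(\sqrt3)^{n-1}$ by Malikiosis \cite{Mal}, who could replace
$\sqrt3$ by $\sqrt[3]{40/9}$ for $0$-symmetric bodies.

Bey, Henk, Henze and Linke \cite{BHHL} studied the version without integer
parts,
\begin{equation}\label{eq:weak}
\LE(K)\leq\LL(K):=\prod_{i=1}^n\left(\frac1{\lambda_i(DK)}+1\right),
\end{equation}
which still yields Theorem \ref{thm_mink} when applied to large dilates. They
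verified it for lattice parallelepipeds and $0$-symmetric lattice-face
polytopes. Since then, three bounds of a similar shape have been found for
arbitrary bodies. With $\lambda_i=\lambda_i(DK)$, Freyer and Lucas \cite{FL},
Tointon \cite{Tointon}, and Wang and Xue \cite{WX} bounded $\LE(K)$ by
\[
\prod_{i=1}^n\left(\frac1{\lambda_i}+n\right),\qquad
\prod_{i=1}^n\left(\frac1{\lambda_i}+\frac{\lambda_n}{\lambda_i}\right)
\qquad\text{and}\qquad
\prod_{i=1}^n\left(\frac1{\lambda_i}+i\right),
\]
respectively. Our main result improves on all three. Two sets are called
unimodularly equivalent if an affine map preserving $\Z^n$ takes one onto the
other.

\begin{theorem}\label{thm_main}
Every $K\in\K^n$ satisfies
\[
\LE(K)\leq\prod_{i=1}^n\left(\frac1{\lambda_i(DK)}+1\right).
\]
Equality holds if and only if $K$ is unimodularly equivalent to a box
$[0,m_1]\times\dots\times[0,m_n]$ with positive integers $m_1,\dots,m_n$.
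\end{theorem}

We do not settle Conjecture \ref{conj_main} itself. The integer parts can,
however, be restored when the factors in \eqref{eq:floor} are equal or far
enough apart. For a non-empty compact convex set $A\subset\R^k$ let
$w(A)=\min_{u\in\Z^k\setminus\{0\}}\max_{x,y\in A}u^\intercal(x-y)$ be its
lattice width, and for $A\in\K^k$ let $\mu(A)=\min\{\mu>0:\mu A+\Z^k=\R^k\}$ be
its covering radius. The {\em flatness constant}
\[
\Flt(k)=\sup\{\mu(A)\,w(A):A\in\K^j,\ 1\leq j\leq k\}
\]
is finite. In fact, it is $O(k^2)$ by Kannan and Lov\'asz \cite{KL}, and
$O(k\log^3(2k))$ by Reis and Rothvoss \cite{RR}.

\begin{theorem}\label{thm_gap}
Let $K\in\K^n$, and let $q_i>1/\lambda_i(DK)$, $i\in[n]$, be integers. Suppose
that for each $i\in[n-1]$ either $q_{i+1}$ divides $q_i$ or
$q_i\geq q_{i+1}+3\,\Flt(i)$. Then $\LE(K)\leq q_1\cdots q_n$.
\end{theorem}

The case in which $q_{i+1}$ always divides $q_i$ is due to Henk \cite{Henk}.
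The two theorems have the following consequences for the conjecture.

\begin{corollary}\label{cor_floor}
Let $K\in\K^n$.
\begin{itemize}
\item[i)] If all $1/\lambda_i(DK)$ are integers, then $K$ satisfies
\eqref{eq:floor}.
\item[ii)] There is a $t_0=t_0(K)$ such that $tK+v$ satisfies \eqref{eq:floor}
for all real $t\geq t_0$ and all $v\in\R^n$.
\item[iii)] In any case, $K$ satisfies \eqref{eq:floor} up to the factor
$(4/3)^n$.
\end{itemize}
\end{corollary}

The approach to \eqref{eq:weak} in \cite{BHHL} goes through the Ehrhart
polynomial $\LE(kP)=\sum_{i=0}^n\lE_i(P)k^i$, $k\in\N$, of a lattice polytope
$P\in\K^n$. Let $\sigma_i(P)$ be the $i$th elementary symmetric polynomial in
the numbers $1/\lambda_j(DP)$, so that $\LL(kP)=\sum_{i=0}^n\sigma_i(P)k^i$. The
inequalities $\lE_i(P)\leq\sigma_i(P)$ are false in general
\cite[Prop.~1.1]{BHHL} and true for parallelepipeds \cite[Thm.~1.2]{BHHL}. For
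lattice zonotopes, that is, Minkowski sums of lattice segments, they were
obtained there up to the factors $n!/i!$ and $\binom ni(n-i)^{(n-i)/2}$. It
turns out that no factor is needed.

\begin{theorem}\label{thm_zono}
Every lattice zonotope $Z\in\K^n$ satisfies
\[
\lE_i(Z)\leq\sigma_i(Z),\quad i=0,\dots,n.
\]
\end{theorem}

Lattice boxes give equality for every $i$. Finally, let $\pi_i:\R^n\to\R^i$ be
the projection onto the first $i$ coordinates. Following Liu \cite{Liu}, a
lattice polytope $P\in\K^n$ is a {\em lattice-face polytope} if
$\pi_i(\aff U\cap\Z^n)=\Z^i$ whenever $U$ is a set of vertices of $P$ with
$\dim\aff U=i<n$. For this class we remove the symmetry assumption from
\cite[Thm.~1.4]{BHHL}.

\begin{theorem}\label{thm_latface}
Every lattice-face polytope $P\in\K^n$ satisfies
\[
\lE_i(P)\leq\prod_{j=1}^i\frac1{\lambda_j(DP)}\leq\sigma_i(P),\quad i=1,\dots,n.
\]
\end{theorem}

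Section 2 contains the proof of Theorem \ref{thm_main}, which we derive from a
packing inequality for finite sets in a normed space. In Section 3 we count
residue classes and deduce Theorem \ref{thm_gap} and Corollary \ref{cor_floor}.
Zonotopes are treated in Section 4, and lattice-face polytopes in Section 5.

\section{General convex bodies}

Given $K\in\K^n$, let $\|\cdot\|$ be the norm with unit ball $DK$, in which $K$
has diameter $1$. Put $\lambda_i=\lambda_i(DK)$, choose linearly independent
$a_1,\dots,a_n\in\Z^n$ with $\|a_i\|=\lambda_i$, and let
$L_i=\lin\{a_1,\dots,a_i\}$, $L_0=\{0\}$. Then
\begin{equation}\label{eq:flag}
\|z\|\geq\lambda_i\quad\text{for all }z\in\Z^n\setminus L_{i-1}.
\end{equation}
Otherwise, for the least $m\leq i$ with $\lambda_m>\|z\|$, the vectors
$a_1,\dots,a_{m-1},z$ would be linearly independent and of norm less than
$\lambda_m$.

The inequality of Theorem \ref{thm_main} uses nothing else about the lattice.
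So, for the next three lemmas, we fix an arbitrary norm on $\R^n$, subspaces
$L_0\subset\dots\subset L_n$ with $\dim L_i=i$, and numbers
$0=\lambda_0<\lambda_1\leq\dots\leq\lambda_n$. Diameters refer to this norm,
while volume and orthogonality are Euclidean. We call a non-empty finite set
$S$ {\em admissible} if its diameter is at most $1$ and
\[
\|x-x'\|\geq\lambda_i\quad\text{for all }i\in[n]\text{ and }x,x'\in S
\text{ with }x-x'\notin L_{i-1}.
\]
Translates and non-empty subsets of admissible sets are admissible. For an
admissible $S\subset L_k$ we put
\[
\theta_k(S)=\#S\cdot\prod_{i=1}^k\frac{\lambda_i}{1+\lambda_i}.
\]

\begin{lemma}\label{lem:slices}
Let $0\leq j<k\leq n$ with $\lambda_{j+1}=\lambda_k=:\lambda$. Let $E$ be the
orthogonal complement of $L_j$ in $L_k$, and write $X_y=\{x\in L_j:x+y\in X\}$
for $X\subset L_k$, $y\in E$. If $S\subset L_k$ is admissible and
$C\subset L_k$ is a non-empty compact convex set of diameter at most $1$, then
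\begin{align}
\vol_k(S+\lambda C)&=\lambda^{k-j}\sum_{a\in S|E}\int_{C|E}
\vol_j(S_a+\lambda C_y)\,dy,\label{eq:slice_vol}\\
\sum_{a\in S|E}\theta_j(S_a)&=\left(\frac{1+\lambda}{\lambda}\right)^{k-j}
\theta_k(S).\label{eq:slice_theta}
\end{align}
\end{lemma}

\begin{proof}
If $x,x'\in S$ have different projections onto $E$, then
$\|x-x'\|\geq\lambda$. Any two interior points of $C$, relative to $L_k$, are at
distance less than $1$. Hence the convex sets $x+\lambda C$ and $x'+\lambda C$
have no common interior point, and they meet in a null set. Therefore
$\vol_k(S+\lambda C)$ is the sum of the volumes of the sets $a+S_a+\lambda C$,
$a\in S|E$. The section of such a set over $a+\lambda y$ is $S_a+\lambda C_y$,
and Fubini's theorem gives \eqref{eq:slice_vol}. Identity
\eqref{eq:slice_theta} just says that $\sum_a\#S_a=\#S$.
\end{proof}

For $\lambda_1=\dots=\lambda_n$, the bound $\theta_n(S)\leq1$ is the classical
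argument of packing translates of $\lambda_nK$ into $(1+\lambda_n)K$
(cf.~\cite{DG,Groemer}). Tointon \cite{Tointon} deals with distinct minima by
packing translates of a squeezed subset of $\lambda_nK$. We keep the full
translates and let them overlap, and we control the overlap by the
Brunn--Minkowski inequality
\[
\vol_k(A+B)^{1/k}\geq\vol_k(A)^{1/k}+\vol_k(B)^{1/k}
\]
for non-empty compact sets $A,B\subset\R^k$ (see \cite{HM}). The next lemma is
the key step. It is essential for the induction that $C$ need not contain $S$.

\begin{lemma}\label{lem:growth}
Let $0\leq k\leq n$ and let $S\subset L_k$ be admissible. Then
$\theta_k(S)\leq1$. Moreover, for every non-empty compact convex set
$C\subset L_k$ of diameter at most $1$ and every $t\geq\lambda_k$,
\begin{equation}\label{eq:growth}
\vol_k(S+tC)\geq\theta_k(S)\,(1+t)^k\,\vol_k(C).
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Let $k\geq1$, and write
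$\lambda=\lambda_k$, $\theta=\theta_k(S)$.

First we prove \eqref{eq:growth} for $t=\lambda$. We apply Lemma
\ref{lem:slices} with $j=k-1$. As $\lambda\geq\lambda_{k-1}$, the induction
hypothesis applies to every pair $S_a$, $C_y$, and so
\begin{equation}\label{eq:start}
\begin{split}
\vol_k(S+\lambda C)&\geq\lambda(1+\lambda)^{k-1}\sum_{a\in S|E}\theta_{k-1}(S_a)
\int_{C|E}\vol_{k-1}(C_y)\,dy\\
&=\theta\,(1+\lambda)^k\,\vol_k(C).
\end{split}
\end{equation}

Next we show $\theta\leq1$. The arithmetic mean $p$ of the points of $S$ is at
distance at most $1-1/\#S$ from each of them. Let $C'$ be the convex hull of $S$
and the norm ball in $L_k$ with center $p$ and radius $1/(2\,\#S)$. Then $C'$
has diameter at most $1$, $\vol_k(C')>0$, and
$S+\lambda C'\subseteq(1+\lambda)C'$. Thus \eqref{eq:start}, applied to $C'$,
gives $\theta\leq1$.

Finally, let $t\geq\lambda$. Since $C$ is convex,
$S+tC=(S+\lambda C)+(t-\lambda)C$. Using in turn the Brunn--Minkowski
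inequality, \eqref{eq:start} and $\theta\leq1$, we get
\begin{equation}\label{eq:BM}
\begin{split}
\vol_k(S+tC)^{1/k}&\geq\vol_k(S+\lambda C)^{1/k}+(t-\lambda)\vol_k(C)^{1/k}\\
&\geq\bigl(\theta^{1/k}(1+\lambda)+t-\lambda\bigr)\vol_k(C)^{1/k}\\
&\geq\theta^{1/k}(1+t)\,\vol_k(C)^{1/k}.
\end{split}
\end{equation}
This is \eqref{eq:growth}.
\end{proof}

The equality case rests on two known facts. If compact sets $A,B\subset\R^k$ of
positive volume give equality in the Brunn--Minkowski inequality, then they are
positively homothetic convex bodies \cite{HM}. And if $C\in\K^k$, $\lambda>0$,
and $(1+\lambda)C$ is the union of finitely many translates of $\lambda C$ with
disjoint interiors, then $C$ is a parallelepiped. The latter is a result of
Groemer \cite[Hilfssatz~2]{Groemer}.

\begin{lemma}\label{lem:equality}
Let $k\geq1$, and let $C\subset L_k$ be a $k$-dimensional compact convex set of
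diameter at most $1$. If $S\subset C$ is admissible and $\theta_k(S)=1$, then
$C=\conv S$ and $C$ is a parallelepiped.
\end{lemma}

\begin{proof}
Again we use induction on $k$. Put $\lambda=\lambda_k$, and let $j<k$ be the
index with $\lambda_j<\lambda_{j+1}=\lambda$. By Lemmas \ref{lem:slices} and
\ref{lem:growth},
\begin{align*}
(1+\lambda)^k\vol_k(C)&\geq\vol_k(S+\lambda C)
=\lambda^{k-j}\sum_{a\in S|E}\int_{C|E}\vol_j(S_a+\lambda C_y)\,dy\\
&\geq\lambda^{k-j}(1+\lambda)^j\sum_{a\in S|E}\theta_j(S_a)\,\vol_k(C)
=(1+\lambda)^k\vol_k(C),
\end{align*}
so equality holds throughout. Being a closed subset of full measure,
$S+\lambda C$ equals $(1+\lambda)C$. Taking convex hulls and cancelling the
summand $\lambda C$ gives $\conv S=C$. If $j=0$, which includes the case $k=1$,
the translates $x+\lambda C$, $x\in S$, have disjoint interiors, and Groemer's
result finishes the proof.

Let $j\geq1$. For $y\in\inter(C|E)$ we have $\vol_j(C_y)>0$. For almost all
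these $y$ and all $a\in S|E$, the chain \eqref{eq:BM}, written in dimension $j$
for $S_a$, $C_y$ and $t=\lambda>\lambda_j$, consists of equalities. The third
one gives $\theta_j(S_a)=1$. By the first one, $S_a+\lambda_jC_y$ is a positive
homothet of $C_y$, and by the second one the ratio is $1+\lambda_j$. Taking
convex hulls and cancelling, we see that $C_y$ is a translate of $\conv S_a$.

Fix $a$ and put $B=\conv S_a$. This set is $j$-dimensional, so it is a
parallelepiped by induction. The sections $C_y$ vary continuously on
$\inter(C|E)$, and hence $C_y=B+c(y)$ for all $y\in\inter(C|E)$, with some
$c(y)\in L_j$. For $0\leq\tau\leq1$, convexity of $C$ gives
\[
B+\tau c(y)+(1-\tau)c(y')\subseteq B+c\bigl(\tau y+(1-\tau)y'\bigr),
\]
so $c$ is affine. Thus $C$ is an affine image of $B\times(C|E)$.

By \eqref{eq:slice_theta}, the set $S|E$ has $((1+\lambda)/\lambda)^{k-j}$
points. The union of the sets $a+\lambda(C|E)$, $a\in S|E$, is
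$(1+\lambda)(C|E)$, and comparing volumes shows that their interiors are
disjoint. By Groemer's result $C|E$ is a parallelepiped, and then so is $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Take the norm, the subspaces $L_i$ and the numbers $\lambda_i$ attached to $K$
at the beginning of this section. We may assume that $S=K\cap\Z^n$ is
non-empty. By \eqref{eq:flag} it is admissible, and Lemma \ref{lem:growth} gives
$\LE(K)/\LL(K)=\theta_n(S)\leq1$.

The box with integer edge lengths $m_1\geq\dots\geq m_n$ has $\lambda_i=1/m_i$,
so it gives equality. Conversely, let $\LE(K)=\LL(K)$. By Lemma
\ref{lem:equality}, $K$ is a lattice parallelepiped. Write its edge vectors as
$m_1v_1,\dots,m_nv_n$, with primitive $v_i\in\Z^n$ and integers
$m_1\geq\dots\geq m_n\geq1$. Since $m_iv_i\in DK$, we have
$m_i\leq1/\lambda_i$. The inequalities $\lE_i(K)\leq\sigma_i(K)$ of
\cite[Thm.~1.2]{BHHL}, or of Theorem \ref{thm_zono}, add up to
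$\LE(K)\leq\LL(K)$, so they are all equalities. For $i=1$ this means
$\sum_jm_j=\sum_j1/\lambda_j$, whence $m_j=1/\lambda_j$ for all $j$. For $i=n$
it then means $|\det(v_1,\dots,v_n)|=1$, as required.
\end{proof}

Large minima can be discarded. Let $d$ be the number of indices $i$ with
$\lambda_i\leq1$. By \eqref{eq:flag}, $K\cap\Z^n$ lies in a translate of $L_d$,
and Lemma \ref{lem:growth} with $k=d$ yields
\begin{equation}\label{eq:truncated}
\LE(K)\leq\prod_{i=1}^d\left(\frac1{\lambda_i}+1\right).
\end{equation}
If $K=-K$, then the points of $K$ have norm at most $1/2$, and $d$ may be
replaced by the number of indices with $\lambda_i\leq1/2$. With the same choices
of $d$, the refined bounds in \cite{Tointon} read
$\LE(K)\leq(1+\nu_d)^d/(\nu_1\cdots\nu_d)$, where $0<\nu_1\leq\dots\leq\nu_d$
and $\nu_i\leq\lambda_i$. They also follow from \eqref{eq:truncated}.

\section{Residue classes and integer parts}

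For a compact convex set $A\subset\R^k$ and a positive integer $r$, let $N_r(A)$
be the number of classes of $\Z^k$ modulo $r\Z^k$ that meet $A$. Malikiosis
\cite[Thm.~4.2.1]{Mal} showed that Conjecture \ref{conj_main} would follow if
$N_r(A)/r^k$ were always non-increasing in $r$. Xue \cite{Xue} recently proved
this discrete monotonicity property for $k\leq2$. We establish it in every
dimension for moduli whose difference exceeds a constant that depends only
on~$k$.

\begin{lemma}\label{lem:monotone}
Let $A\subset\R^k$ be compact and convex, and let $r,s$ be positive integers
such that $r$ divides $s$ or $s\geq r+3\,\Flt(k)$. Then
\[
\frac{N_s(A)}{s^k}\leq\frac{N_r(A)}{r^k}.
\]
\end{lemma}

\begin{proof}
If $r$ divides $s$, then each class modulo $r$ splits into $(s/r)^k$ classes
modulo $s$, and the claim is clear. Otherwise we use induction on $k$, starting
from $k=0$, where the inequality holds for all $r,s$. We may assume that $A$ is
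non-empty and equal to $\conv(A\cap\Z^k)$. Then $w(A)=0$ if $\dim A<k$. Put
$m=\lfloor s/r\rfloor\geq1$.

Suppose first that $w(A)<mr$. After a unimodular transformation, the last
coordinate takes on $A$ at most $mr$ consecutive integer values $h$, and hence
at most $m$ values in each class modulo $r$. For the corresponding sections
$A_h\subset\R^{k-1}$, the induction hypothesis gives
\[
N_s(A)\leq\sum_hN_s(A_h)\leq\Bigl(\frac sr\Bigr)^{k-1}\sum_hN_r(A_h)
\leq\Bigl(\frac sr\Bigr)^{k-1}m\,N_r(A)\leq\Bigl(\frac sr\Bigr)^kN_r(A).
\]

Now suppose that $w(A)\geq mr$. Since $s+r<(m+2)r\leq3mr$, the covering radius
$\mu=\mu(A)$ satisfies
\[
\mu\leq\frac{\Flt(k)}{mr}\leq\frac{s-r}{3mr}\leq\frac{s-r}{s+r}.
\]
Thus $\mu<1$ and $(1+\mu)/s\leq(1-\mu)/r$. For $B\in\K^k$ let
$\delta(B)=\vol_k((B+\Z^k)\cap[0,1)^k)$. Cutting $[0,q)^k$ into unit cubes, we
find for every positive integer $q$ that
\[
q^k\,\delta\bigl(\tfrac1qB\bigr)=\vol_k\bigl((B+q\Z^k)\cap[0,q)^k\bigr)
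=\int_{[0,1)^k}N_q(B-u)\,du.
\]
The integrand depends only on the class of $u$ modulo $\Z^k$. Every such class
has a representative $u\in\mu A$, for which $A\subseteq(1+\mu)A-u$. It also has
a representative $u\in-\mu A$, for which $(1-\mu)A-u\subseteq A$. Consequently,
\[
\frac{N_s(A)}{s^k}\leq\delta\Bigl(\frac{1+\mu}sA\Bigr)
\leq\delta\Bigl(\frac{1-\mu}rA\Bigr)\leq\frac{N_r(A)}{r^k}.
\]
The middle inequality holds because $\delta$ is translation invariant and the
larger dilate of $A$ contains a translate of the smaller one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gap}]
We follow the reduction of Malikiosis \cite{Mal}. After a unimodular
transformation, the subspaces in \eqref{eq:flag} are $L_i=\R^i\times\{0\}$. Let
$M_i(q)$ be the number of classes of $\Z^n$ modulo $q(\Z^n\cap L_i)$ that meet
$K$. Then $M_0(q)=\LE(K)$ and $M_n(q)\leq q^n$.

If $x,x'\in K$ and $x-x'=q_iz$ with $z\in\Z^n$, then
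$\|z\|\leq1/q_i<\lambda_i$, and so $z\in L_{i-1}$ by \eqref{eq:flag}. Hence
$M_i(q_i)=M_{i-1}(q_i)$ for all $i\in[n]$. Moreover, $M_i(q)$ is the sum of
$N_q$ over the sections $\{x\in\R^i:(x,h)\in K\}$, $h\in\Z^{n-i}$. So Lemma
\ref{lem:monotone} gives, for $i\in[n-1]$,
\[
M_i(q_i)\leq\Bigl(\frac{q_i}{q_{i+1}}\Bigr)^iM_i(q_{i+1})
=\Bigl(\frac{q_i}{q_{i+1}}\Bigr)^iM_{i+1}(q_{i+1}).
\]
Altogether,
$\LE(K)=M_1(q_1)\leq q_n^n\prod_{i=1}^{n-1}(q_i/q_{i+1})^i=q_1\cdots q_n$.
\end{proof}

By Xue's theorem, the hypothesis can be relaxed to $q_i\geq q_{i+1}$ for
$i=1,2$.

\begin{proof}[Proof of Corollary \ref{cor_floor}]
Put $\ell_i=1/\lambda_i(DK)$. Part i) is a special case of Theorem
\ref{thm_main}.

ii): The factors in \eqref{eq:floor} for $tK+v$ are
$q_i=\lfloor t\ell_i+1\rfloor$. If $\ell_i=\ell_{i+1}$, then $q_i=q_{i+1}$.
Otherwise $q_i-q_{i+1}>t(\ell_i-\ell_{i+1})-1$, which is at least $3\,\Flt(i)$
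as soon as $t\geq(3\,\Flt(i)+1)/(\ell_i-\ell_{i+1})$. So Theorem \ref{thm_gap}
applies for all large $t$.

iii): Let $q_i=\lfloor\ell_i+1\rfloor$, and let $p_i$ be the least power of $2$
with $p_i\geq q_i$. Let $d$ be the number of indices with $\ell_i\geq1$. Then
$p_i=q_i=1$ for $i>d$, and $p_i\leq2q_i-2$ for $i\leq d$. We use
\eqref{eq:truncated} twice and Theorem \ref{thm_gap}, for the numbers $p_i$,
once. Together with the arithmetic-geometric mean inequality this gives
\[
\LE(K)^3\leq\prod_{i=1}^d(q_i+1)^2(2q_i-2)
\leq\prod_{i=1}^d\Bigl(\frac{4q_i}3\Bigr)^3.\qedhere
\]
\end{proof}

\section{Lattice zonotopes}

Up to a lattice translation, we have $Z=\sum_{j=1}^m[0,v_j]$ with $v_j\in\Z^n$.
Let $\mathcal I_i$ be the family of $i$-element sets $J\subseteq[m]$ for which
the $v_j$, $j\in J$, are linearly independent. For $J\in\mathcal I_i$ put
$P_J=\sum_{j\in J}[0,v_j]$, $H_J=\lin P_J$ and $\Lambda_J=H_J\cap\Z^n$.
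Stanley's formula, in the form of \cite[Prop.~2.1]{BHHL}, states that
\begin{equation}\label{eq:stanley}
\lE_i(Z)=\sum_{J\in\mathcal I_i}\frac{\vol_i(P_J)}{\det\Lambda_J}.
\end{equation}
For $i=n$ this is the formula $\vol(Z)=\sum_{B\in\mathcal I_n}\vol(P_B)$, which
is valid for arbitrary real generators. Applying it to the zonotope
$Z|H_J^\perp$ gives, as in \cite{BHHL},
\begin{equation}\label{eq:projection}
\vol_i(P_J)\,\vol_{n-i}(Z|H_J^\perp)
=\sum_{B\in\mathcal I_n,\,B\supseteq J}\vol(P_B),\quad J\in\mathcal I_i.
\end{equation}
The following lemma combines Lemmas 2.1 and 2.2 of \cite{BHHL}. We include a
short proof.

\begin{lemma}[cf.~\cite{BHHL}]\label{lem:matching}
For $B\in\mathcal I_n$ and $i\in[n]$,
\[
\sum_{J\subseteq B,\,\#J=i}\ \prod_{l=1}^i\frac1{\lambda_l(DZ\cap H_J,\Lambda_J)}
\leq\sigma_i(Z).
\]
\end{lemma}

\begin{proof}
Choose $a_k$ and $L_k$ as in \eqref{eq:flag} for $K=Z$. Let $M$ be the matrix
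whose columns are the coordinate vectors of the $v_j$, $j\in B$, in the basis
$a_1,\dots,a_n$. Since $M$ is invertible, so is the matrix of its $i\times i$
minors. A non-zero term in the determinant of the latter yields a bijection
$J\mapsto I(J)$, from the $i$-subsets of $B$ to those of $[n]$, such that the
minor of $M$ with rows $I(J)$ and columns $J$ is non-zero.

Let $I(J)=\{k_1<\dots<k_i\}$. A vector of $H_J$ is then determined by its
coordinates with indices $k_1,\dots,k_i$, so
$\dim(H_J\cap L_{k_l-1})\leq l-1$. Among any $l$ linearly independent vectors of
$\Lambda_J$, one therefore lies outside $L_{k_l-1}$. By \eqref{eq:flag} we get
$\lambda_l(DZ\cap H_J,\Lambda_J)\geq\lambda_{k_l}(DZ)$. Hence the term of $J$ is
at most $\prod_{k\in I(J)}1/\lambda_k(DZ)$, and these products sum to
$\sigma_i(Z)$.
\end{proof}

In \cite{BHHL} the projection in \eqref{eq:projection} is estimated by the lower
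bound in Minkowski's second theorem. We compare it with the complementary
central section instead. This bounds $\lE_i(Z)$ by a weighted mean of the sums
in Lemma \ref{lem:matching}.

\begin{proof}[Proof of Theorem \ref{thm_zono}]
For $i=0$ both sides equal $1$. Let $i\geq1$ and $J\in\mathcal I_i$, and write
$\rho_J=\prod_{l=1}^i1/\lambda_l(DZ\cap H_J,\Lambda_J)$. The body $\frac12DZ$ is
a $0$-symmetric translate of $Z$. By the Brunn--Minkowski inequality, the
central section is the largest of its sections parallel to $H_J$. Theorem
\ref{thm_mink}, applied in $H_J$, now gives
\[
\frac{\vol(Z)}{\vol_{n-i}(Z|H_J^\perp)}\leq\vol_i\bigl(\tfrac12DZ\cap H_J\bigr)
\leq\rho_J\det\Lambda_J.
\]
Together with \eqref{eq:projection} this shows
\[
\frac{\vol_i(P_J)}{\det\Lambda_J}
\leq\rho_J\sum_{B\in\mathcal I_n,\,B\supseteq J}\frac{\vol(P_B)}{\vol(Z)}.
\]
We sum over $J$ and use \eqref{eq:stanley} and Lemma \ref{lem:matching} to
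conclude that
\[
\lE_i(Z)\leq\sum_{B\in\mathcal I_n}\frac{\vol(P_B)}{\vol(Z)}
\sum_{J\subseteq B,\,\#J=i}\rho_J\leq\sigma_i(Z).\qedhere
\]
\end{proof}

\section{Lattice-face polytopes}

By a theorem of Liu \cite[Thm.~1.1]{Liu}, a lattice-face polytope $P\in\K^n$ has
the Ehrhart coefficients
\begin{equation}\label{eq:liu}
\lE_i(P)=\vol_i(\pi_i(P)),\quad i\in[n].
\end{equation}
As in \cite[Lem.~3.2]{BHHL}, we lift lattice vectors from the projections.
Doing so in the difference body makes symmetry unnecessary.

\begin{lemma}\label{lem:lift}
Let $P\in\K^n$ be a lattice-face polytope. Then, for $1\leq j\leq i\leq n$,
\[
\lambda_j(D\pi_i(P),\Z^i)\geq\lambda_j(DP).
\]
\end{lemma}

\begin{proof}
We may assume $i<n$. Preimages of linearly independent vectors are linearly
independent. So it suffices to show, for $\lambda>0$, that each
$z\in\lambda D\pi_i(P)\cap\Z^i$ has a preimage in $\lambda DP\cap\Z^n$. With $v$
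running through the vertices of $P$, we have
\[
\lambda DP=\Bigl\{\sum_vc_vv:\sum_vc_v=0,\ \sum_v|c_v|\leq2\lambda\Bigr\}.
\]
Choose such coefficients with $z=\sum_vc_v\pi_i(v)$ and with support $U$ as
small as possible.

We claim that the points $\pi_i(v)$, $v\in U$, are affinely independent.
Otherwise there is a non-zero $(b_v)_{v\in U}$ with $\sum_vb_v=0$ and
$\sum_vb_v\pi_i(v)=0$. After a change of sign, $\sum_v\sgn(c_v)b_v\leq0$, and
then some term of this sum is negative. As $\tau$ increases from $0$, the sum
$\sum_v|c_v+\tau b_v|$ does not increase until a first coefficient vanishes.
This contradicts the choice of $U$.

We can therefore extend $U$ to a set $U'$ of $i+1$ vertices with affinely
independent images. Then $\pi_i$ maps $\aff U'$ bijectively onto $\R^i$, and by
the lattice-face property the inverse $\psi$ takes $\Z^i$ into $\Z^n$. Thus
$\sum_vc_vv=\psi(z)-\psi(0)$ is the desired preimage.
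\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_latface}]
By \eqref{eq:liu}, Theorem \ref{thm_mink} and Lemma \ref{lem:lift},
\[
\lE_i(P)\leq\prod_{j=1}^i\frac1{\lambda_j(D\pi_i(P),\Z^i)}
\leq\prod_{j=1}^i\frac1{\lambda_j(DP)},
\]
and the last product is one of the terms of $\sigma_i(P)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHW}
U.~Betke, M.~Henk and J.M.~Wills, \emph{Successive-minima-type inequalities},
Discrete Comput. Geom. \textbf{9} (1993), 165--175.

\bibitem{BHHL}
C.~Bey, M.~Henk, M.~Henze and E.~Linke, \emph{Notes on lattice points of
zonotopes and lattice-face polytopes}, Discrete Math. \textbf{311} (2011),
634--644; arXiv:1006.5574.

\bibitem{DG}
L.~Danzer and B.~Gr\"unbaum, \emph{\"Uber zwei Probleme bez\"uglich konvexer
K\"orper von P.~Erd\H{o}s und von V.L.~Klee}, Math. Z. \textbf{79} (1962), 95--99.

\bibitem{FL}
A.~Freyer and E.~Lucas, \emph{Interpolating between volume and lattice point
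enumerator with successive minima}, Monatsh. Math. \textbf{198} (2022), 717--740.

\bibitem{Groemer}
H.~Groemer, \emph{Absch\"atzungen f\"ur die Anzahl der konvexen K\"orper, die
einen konvexen K\"orper ber\"uhren}, Monatsh. Math. \textbf{65} (1961), 74--81.

\bibitem{Gruber2007}
P.M.~Gruber, \emph{Convex and Discrete Geometry}, Springer, 2007.

\bibitem{Henk}
M.~Henk, \emph{Successive minima and lattice points}, Rend. Circ. Mat. Palermo
(2) Suppl. \textbf{70} (2002), 377--384.

\bibitem{HM}
R.~Henstock and A.M.~Macbeath, \emph{On the measure of sum-sets. I. The theorems
of Brunn, Minkowski, and Lusternik}, Proc. London Math. Soc. (3) \textbf{3}
(1953), 182--194.

\bibitem{KL}
R.~Kannan and L.~Lov\'asz, \emph{Covering minima and lattice-point-free convex
bodies}, Ann. of Math. (2) \textbf{128} (1988), 577--602.

\bibitem{Liu}
F.~Liu, \emph{A note on lattice-face polytopes and their Ehrhart polynomials},
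Proc. Amer. Math. Soc. \textbf{137} (2009), 3247--3258.

\bibitem{Mal}
R.~Malikiosis, \emph{A discrete analogue for Minkowski's second theorem on
successive minima}, Adv. Geom. \textbf{12} (2012), 365--380; arXiv:1001.3729.

\bibitem{MalEll}
R.~Malikiosis, \emph{Lattice-point enumerators of ellipsoids}, Combinatorica
\textbf{33} (2013), 733--744.

\bibitem{RR}
V.~Reis and T.~Rothvoss, \emph{The subspace flatness conjecture and faster
integer programming}, Proc. 64th IEEE Symposium on Foundations of Computer
Science, 2023.

\bibitem{Tointon}
M.~Tointon, \emph{New bounds in the discrete analogue of Minkowski's second
theorem}, Discrete Anal. 2024:7, 6 pp.

\bibitem{WX}
J.~Wang and F.~Xue, \emph{Bounds for lattice points in terms of volume and
successive minima}, preprint, 2026, arXiv:2610.41125.

\bibitem{Xue}
F.~Xue, \emph{The discrete monotonicity property in rank two}, preprint, 2026,
arXiv:2610.39026.

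\end{thebibliography}

\end{document}
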